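\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\H}{\mathrm{H}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\EHM}{\mathbf{EHM}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\title[The number of variables in period relations]{A bound on the number of variables in relations between periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

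\begin{document}

\begin{abstract}
According to the conjecture of Kontsevich and Zagier, two semi-algebraic integrals with the same value are related by additivity, change of variables, and the Newton--Leibniz formula. These rules may introduce any number of auxiliary variables. We prove that if a relation between integrals in $n$ variables follows from the rules, then it follows from them in $2n+1$ variables. The same bound holds for Ayoub's presentation of periods by Stokes' formula on cubes, and both bounds improve to $n+1$ in the mixed Tate case. With rational coefficients, we also prove the conjecture of Ayoub and Barbieri-Viale on Nori $n$-motives in weights at least $-n$, and in all weights up to replacing $n$ with $2n$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The rules of Kontsevich and Zagier}

In this paper, semi-algebraic sets and maps are defined over the field of real algebraic numbers. An \emph{integral in $p$ variables} is a pair $[G,f]$, where $G\subset\RR^p$ is a semi-algebraic set and $f\colon G\to\RR$ is an absolutely integrable semi-algebraic function. The numbers $\int_Gf$ are the real \emph{periods}. Linear relations between them arise from three rules, in which all the integrals are required to converge absolutely.
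\begin{itemize}
\item[(R1)] \emph{Additivity.} We have $[G,f+f']=[G,f]+[G,f']$ and $[G\sqcup G',f]=[G,f]+[G',f]$, and $[G,f]=0$ if $G$ has measure zero.
\item[(R2)] \emph{Change of variables.} If $\varphi\colon G\to G'$ is a semi-algebraic diffeomorphism between open subsets of $\RR^p$, then $[G',f]=[G,(f\circ\varphi)\,|\det\varphi'|]$.
\item[(R3)] \emph{Newton--Leibniz.} Let $a<b$ be semi-algebraic functions on $B\subset\RR^{p-1}$, and let $F(x,t)$ be a semi-algebraic function on $\{a(x)\leq t\leq b(x)\}$ which is continuous in $t$. Then
\[
[\{a(x)<t<b(x)\},\partial_tF]=[B,F(x,b(x))-F(x,a(x))].
\]
\end{itemize}
Let $\KZ_m$ be the abelian group generated by the integrals in at most $m$ variables, modulo the instances of these rules in at most $m$ variables. Scaling integrands makes it a $\QQ$-vector space. Set $\KZ=\varinjlim\KZ_m$. The conjecture of Kontsevich and Zagier \cite[Conjecture~1]{KZ} predicts that integration $\KZ\to\RR$ is injective.

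Ayoub \cite[Conjecture~1.1]{AyoubKZ} proposed a variant with a single rule. Let $k$ be a subfield of $\CC$, and let $\cO_m$ be the ring of holomorphic functions near the closed unit polydisk of $\CC^m$ which are algebraic over $k(z_1,\ldots,z_m)$. The \emph{Stokes elements}
\[
\St_i(F)=\frac{\partial F}{\partial z_i}-F|_{z_i=1}+F|_{z_i=0}\qquad(F\in\cO_m,\ 1\leq i\leq m)
\]
have integral zero on $[0,1]^m$. For $k=\QQ$, they conjecturally span the kernel of integration on $\bigcup_m\cO_m$.

Neither formulation limits the number of variables used in the proof of a given identity, and Ayoub observed that an identity in one variable may need a second one \cite[Section~1]{AyoubKZ}. One is thus led to ask whether, for identities in $n$ variables, this number can be bounded in terms of $n$ alone. Periods in one variable are governed by $1$-motives, and their relations come from curves by the work of Ayoub--Barbieri-Viale \cite{ABV} and Huber--W\"ustholz \cite{HW}. For $n\geq2$, we are not aware of any earlier bound.

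\subsection{The bounds}

Our main result answers this question (see Theorems~\ref{thm:KZ} and~\ref{thm:cubes} below).

\begin{theorem}\label{thm:main}
Let $n\geq0$ be an integer.
\begin{enumerate}
\item An element of $\KZ_n$ which vanishes in $\KZ$ vanishes in $\KZ_{2n+1}$.
\item An element of $\cO_n$ which is a sum of Stokes elements is a sum of Stokes elements in $2n+1$ variables.
\end{enumerate}
\end{theorem}

The theorem is unconditional. It shows in particular that each of the two conjectures is equivalent to its form with at most $2n+1$ variables.

We obtain better bounds under cohomological hypotheses. An integral has a \emph{model}, which expresses it as a period of a differential form $\omega$ on a pair of varieties $(U,D)$. If the classes of the forms involved have weight at most $w$, then $\max(n,w)+1$ variables suffice. If the pairs are mixed Tate over a number field, then $n+1$ variables suffice. The latter case includes multiple zeta values of weight $n$, with the models of Goncharov--Manin \cite{GM}. It also includes the values
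\[
\mathrm{Li}_n(a)=\int_{[0,1]^n}\frac{a\,\d z_1\cdots\d z_n}{1-az_1\cdots z_n}\qquad(a\in\overline{\QQ},\ |a|<1),
\]
whose model is the pair underlying the polylogarithm motive of Dupont--Fres\'an \cite{DF}. For Stokes elements, $n+1$ cannot be lowered (Remark~\ref{rem:sharp}). We do not know whether $n+1$ variables always suffice.

The proof turns a derivation of a relation into a morphism $K\to M$ of complexes of varieties, such that the integrand is pulled back from $M$ and the domain of integration becomes a boundary in $M$. The term of $M$ in degree $-q$ accounts for integrals in $q$ variables. When $M$ is smooth, that term only contributes cohomology of weights at least $q$, whereas the integrand has weight at most $2n$. Since morphisms of mixed Hodge structures are strict, the terms with $q>2n$ can be discarded. The link between weights and naive truncations of complexes goes back to Deligne \cite{Deligne}, and underlies the weight complexes of Gillet--Soul\'e \cite{GS} and Bondarko \cite{Bondarko}.

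\subsection{Nori $n$-motives}

The same question has a categorical form. Let $\EHM$ be Nori's category of effective homological motives over $k$, with rational coefficients. It is the diagram category attached to the groups $\H_i(X,Y)$ of pairs of varieties, with their functoriality and boundary maps. Following \cite[Section~3]{ABV}, let $\EHM'_n$ be the diagram category obtained by using only the degrees $i\leq n$. Let $\EHM_n\subset\EHM$ be the smallest full subcategory which contains the $\H_i(X,Y)$ for $i\leq n$ and is stable under subquotients and extensions.

Ayoub and Barbieri-Viale conjectured that the functor $\EHM'_n\to\EHM_n$ is an equivalence, and proved it for $n\leq1$. We prove the following for every $n$ (see Theorem~\ref{thm:nori} below).

\begin{theorem}\label{thm:introNori}
The functor $\EHM'_n\to\EHM$ induces an equivalence between the full subcategories of objects of weights at least $-n$.
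\end{theorem}

This covers, for instance, the homology of all proper pairs in degrees at most $n$. Moreover, the objects of $\EHM_n$ have weights at least $-2n$. Hence, the functor $\EHM'_n\to\EHM'_{2n}$ factors as
\[
\EHM'_n\longrightarrow\EHM_n\longrightarrow\EHM'_{2n},
\]
and the second arrow is fully faithful. The conjecture itself remains open for objects with weights below $-n$.

\subsection{Overview}
Section~\ref{sec:truncation} proves the truncation theorem on which all our results rest. We apply it to integrals in Section~\ref{sec:integrals} and to Nori motives in Section~\ref{sec:nori}. Appendix~\ref{app:models} explains how to replace varieties with smooth or affine ones. Appendix~\ref{app:symbol} shows that the passage from integrals to cohomology respects the three rules.

\subsection{Notation and conventions related to complexes of varieties}

We fix a subfield $k\subset\CC$. A \emph{variety} is a reduced separated $k$-scheme of finite type. Its homology is the rational singular homology of its complex points.

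Consider the additive category whose objects are finite formal direct sums of varieties, and whose morphisms are matrices of $\QQ$-linear combinations of morphisms of varieties. A \emph{complex} is a bounded chain complex $K=(\cdots\to K_p\to K_{p-1}\to\cdots)$ in this category. It is \emph{smooth} or \emph{affine} if all the varieties in it are. It has \emph{level $m$} if $K_p=0$ for $p<-m$.

The total complex of singular chains defines groups $\H_i(K)$ and $\H^i(K,\Lambda)$, where $\Lambda$ is $\QQ$ or $\CC$. A morphism of complexes is an \emph{equivalence} if it induces isomorphisms on homology. These groups carry functorial mixed Hodge structures, which extend those of Deligne and are compatible with the long exact sequences of cones; see \cite{Deligne} and \cite[Chapters~6 and~10]{HMS}. The weights of $\H^q(X)$ lie in $[0,2q]$, and in $[q,2q]$ if $X$ is smooth.

For a closed subvariety $Y\subset X$, we write $K(X,Y,i)$ for the complex $Y\to X$ with $X$ in degree $-i$. It has level $i$, and its $\H_0$ is $\H_i(X,Y)$. Suppose that $U$ is smooth of pure dimension $p$ and that $D\subset U$ is a strict normal crossing divisor. The \emph{strata complex} $S(U,D)$ has the intersections $D_I$ of components of $D$ in degree $|I|-p$, with $D_\emptyset=U$. It is smooth of level $p$, and the natural morphism $S(U,D)\to K(U,D,p)$ is an equivalence.

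\section{Truncating relations between symbols}\label{sec:truncation}

The goal of this section is Theorem~\ref{thm:truncation}, which bounds the level of the complexes needed to account for a relation.

\subsection{The group of symbols}

Consider the pairs $(K,\alpha)$ consisting of a complex and a class $\alpha\in\H^0(K,\Lambda)$. A morphism $(K,\alpha)\to(K',\alpha')$ is a homotopy class of morphisms $g\colon K\to K'$ with $g^*\alpha'=\alpha$. This category is filtered. Indeed, any two objects map to their direct sum. If $g_1$ and $g_2$ are parallel morphisms, then $(g_1-g_2)^*\alpha'=0$, so $\alpha'$ extends to the cone of $g_1-g_2$, where they become homotopic.

\begin{definition}
The \emph{group of symbols} is $\cP_\Lambda=\varinjlim_{(K,\alpha)}\H_0(K)$. The image of $\gamma\in\H_0(K)$ at the index $(K,\alpha)$ is denoted by $[K,\alpha,\gamma]$.
\end{definition}

Since the colimit is filtered, $[K,\alpha,\gamma]$ vanishes if and only if there is a morphism $g\colon K\to M$ such that
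\begin{equation}\label{eq:witness}
\alpha\in g^*\H^0(M,\Lambda)\quad\text{and}\quad g_*\gamma=0.
\end{equation}
We call such a morphism a \emph{witness} for $(K,\alpha,\gamma)$.

A sum of symbols is the symbol of the direct sum. Using the diagonal $K\to K\oplus K$, we see that symbols are additive in $\alpha$ as well as in $\gamma$. For $K=K(X,Y,i)$, we simply write $[X,Y,\alpha,\gamma]$. The identity
\begin{equation}\label{eq:functoriality}
[K,g^*\alpha,\gamma]=[K',\alpha,g_*\gamma]
\end{equation}
applies to morphisms of pairs. It also applies to the boundary map of a triple $Z\subset Y\subset X$, which is induced by the morphism $K(X,Y,i)\to K(Y,Z,i-1)$ given by $\pm\mathrm{id}_Y$.

Let $Y\subset X$ be closed subvarieties of a smooth variety, with $\dim X\leq p$. A regular $p$-form on the ambient variety whose restriction to $Y$ vanishes defines, by integration, a class in $\H^p(X,Y;\CC)$. We denote the form and its class by the same letter.

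\begin{lemma}\label{lem:stokes}
The following identities hold in $\cP_\CC$.
\begin{enumerate}
\item Let $U$ be smooth of dimension $p+1$, let $D'\subset D\subset U$ be closed of dimension at most $p$, and let $\eta$ be a $p$-form on $U$ whose restriction to $D'$ vanishes. For $\gamma\in\H_{p+1}(U,D)$, we have
\[
[U,D,\d\eta,\gamma]=[D,D',\eta,\partial\gamma].
\]
\item Let $U$ be smooth of dimension $p$, let $D\subset U$ be closed of dimension less than $p$, and let $\omega$ be a $p$-form on $U$. For $\gamma\in\H_p(U,D)$, we have
\[
[U\times\AA^1,\ D\times\AA^1\cup U\times\{0,1\},\ \omega\wedge\d t,\ \gamma\times[0,1]]=[U,D,\omega,\gamma].
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Stokes' formula, the transpose of $\partial$ sends $\eta$ to $\d\eta$, so (1) is a case of \eqref{eq:functoriality}. For (2), apply (1) to the form $(-1)^pt\omega$, whose restriction to $D\times\AA^1\cup U\times\{0\}$ vanishes. Modulo this subvariety, the boundary of $\gamma\times[0,1]$ is the image of $(-1)^p\gamma$ under $x\mapsto(x,1)$, and we conclude by \eqref{eq:functoriality}.
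\end{proof}

\subsection{Weights and levels}

The terms of degree less than $-m$ of a complex $M$ form a subcomplex $M_{<-m}$. The quotient $M_{\geq-m}$ has level $m$.

\begin{lemma}\label{lem:weights}
Let $M$ be a complex.
\begin{enumerate}
\item If $M$ has level $n$, then $\H^0(M,\Lambda)$ has weights at most $2n$.
\item If $M$ is smooth, then $W_m\H^0(M,\Lambda)$ lies in the image of $\H^0(M_{\geq-m},\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mixed Hodge structure $\H^0(M)$ is an iterated extension of subquotients of the $\H^q(M_{-q})$. This gives (1). If $M$ is smooth, it also shows that $\H^0(M_{<-m})$ has weights greater than $m$. Now (2) follows from the exact sequence $\H^0(M_{\geq-m})\to\H^0(M)\to\H^0(M_{<-m})$.
\end{proof}

\subsection{Mixed Tate complexes}

This subsection is only needed for the bound $n+1$ in the mixed Tate case. A smooth complex $K$ has a motive $LK$ in Voevodsky's category $\DM^{\mathrm{eff}}(k)$ with rational coefficients \cite{Voevodsky}. We call $K$ \emph{mixed Tate} if $k$ is algebraic over $\QQ$ and $K$ descends to a number field over which its motive lies in the triangulated category generated by the $\QQ(j)$.

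Over a number field, the latter category has a $\mathrm{t}$-structure whose heart is the abelian category of mixed Tate motives. There are no morphisms of degree at least $2$ between objects of the heart, so every object is the sum of its shifted homology objects; see \cite[Section~1]{DG}.

\begin{proposition}\label{prop:tate}
Let $k$ be a number field, and let $K$ be a smooth complex of level $m$ whose motive is mixed Tate over $k$. Let $N\subset\H_0(K)$ be the realization of a submotive of $\H_0(LK)$. Then there is a smooth complex $M$ of level $m$ and a morphism $K\to M$ whose kernel on $\H_0$ is $N$.
\end{proposition}

\begin{proof}
Let $E$ be the quotient of $\H_0(LK)$ by the submotive. The splitting of $LK$ gives a morphism $u\colon LK\to E$ whose kernel on $\H_0$ is $N$. By Lemma~\ref{lem:weights}(1), the motive $E$ is an iterated extension of objects $\QQ(j)$ with $0\leq j\leq m$.

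Let $\mathbf{D}$ be the derived category of presheaves of $\QQ$-vector spaces on smooth varieties. By \cite[Th\'eor\`eme~B.1]{AyoubHopf}, the functor $L\colon\mathbf{D}\to\DM^{\mathrm{eff}}(k)$ is the localization at the \'etale-local and $\AA^1$-equivalences. Its right adjoint $R$, which forgets transfers, is therefore fully faithful. The motivic complex $\QQ(j)$ has no homology sheaves in degrees less than $-j$. Hence, the canonical truncation $\tau_{\geq-m}RE\to RE$ is an \'etale-local equivalence.

Choose a resolution $P$ of $\tau_{\geq-m}RE$ by direct sums of representable presheaves in degrees at least $-m$. Then $LP\simeq E$. Since $K$ is a bounded complex of projective presheaves in degrees at least $-m$, the morphism $u$ comes from a morphism of complexes $K\to P$.

Now $P$ is the filtered union of the subcomplexes $M$ which contain the image of $K$ and consist of finitely many of its summands. These are smooth complexes of level $m$. As $E$ is compact, $LM\to E$ has a section $s$ for some $M$. As $LK$ is compact, the morphism $LK\to LM$ becomes equal to $s\circ u$ after enlarging $M$. Its kernel on $\H_0$ is then $N$.
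\end{proof}

\subsection{The truncation theorem}

\begin{theorem}\label{thm:truncation}
Let $K$ be a complex of level $m$, and suppose that $[K,\alpha,\gamma]=0$ in $\cP_\Lambda$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\alpha$ lies in $W_m\H^0(K,\Lambda)$;
\item[(b)] $K$ is smooth and mixed Tate.
\end{enumerate}
Then there are smooth affine complexes $K'$ and $M'$ of level $m$, an equivalence $\varepsilon\colon K'\to K$, and a witness $g'\colon K'\to M'$ for $(K',\varepsilon^*\alpha,\varepsilon_*^{-1}\gamma)$.
\end{theorem}

\begin{proof}
Choose a witness $g\colon K\to M$. By Proposition~\ref{prop:resolution}, it is equivalent to a morphism $\widetilde g\colon K'\to\widetilde M$ of smooth affine complexes, where $K'$ has level $m$.

In case (a), the class $\varepsilon^*\alpha$ lies both in $W_m$ and in the image of $\widetilde g^*$. By strictness, it is the pullback of a class in $W_m\H^0(\widetilde M,\Lambda)$. By Lemma~\ref{lem:weights}(2), that class comes from $M'=\widetilde M_{\geq-m}$. The composite $K'\to\widetilde M\to M'$ thus satisfies both conditions in \eqref{eq:witness}.

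In case (b), we may assume that $k$ is a number field over which all these complexes and morphisms are defined. The kernel $N$ of $\widetilde g_*$ on $\H_0(K')\simeq\H_0(K)$ underlies a subobject of the system formed by the de Rham realization and the Hodge realizations at all complex embeddings of $k$. The realization functor from mixed Tate motives to such systems is fully faithful, and its essential image is stable under subobjects \cite[Proposition~2.14]{DG}. Proposition~\ref{prop:tate} therefore gives a morphism from $K$ to a smooth complex of level $m$ whose kernel on $\H_0$ is $N$. It is a witness, since $\gamma$ lies in $N$ and $\alpha$ vanishes on $N$. Applying Proposition~\ref{prop:resolution} to it finishes the proof.
\end{proof}

\section{Relations between integrals}\label{sec:integrals}

We now convert a witness of level $m$ into a derivation in $m+1$ variables. The argument is the same for both sets of rules, and we first isolate it.

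\subsection{Integration theories}

\begin{definition}
An \emph{integration theory of level $m$}, with values in a $\QQ$-vector space $\Pi$, consists of the following data:
\begin{itemize}
\item a functor $C_\bullet$ from smooth varieties to complexes of $\QQ$-vector spaces in non-negative degrees, naturally quasi-isomorphic to singular chains;
\item bilinear maps $\langle\ ,\ \rangle\colon C_q(X)\times\Omega^q(X)\to\Pi$ for $q\leq m+1$, such that
\[
\langle f_*\sigma,\omega\rangle=\langle\sigma,f^*\omega\rangle\quad\text{and}\quad\langle\partial\sigma,\eta\rangle=\langle\sigma,\d\eta\rangle
\]
for all chains $\sigma$ of degree at most $m+1$.
\end{itemize}
\end{definition}

Let $K$ be a smooth complex of level $m$. A \emph{cycle} on $K$ is a closed element $\gamma=(\gamma_q)$ of degree $0$ of the total complex $C_\bullet(K)$, so that $\gamma_q\in C_q(K_{-q})$. A \emph{cocycle} is a closed element $\omega=(\omega_q)$ of degree $0$ of the total complex of global forms, with transposed signs, so that $\omega_q\in\Omega^q(K_{-q})$. They have classes in $\H_0(K)$ and $\H^0(K,\CC)$, and we set
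\[
\langle\gamma,\omega\rangle=\sum_{q=0}^m\langle\gamma_q,\omega_q\rangle\in\Pi.
\]

\begin{proposition}\label{prop:integration}
Suppose that $[K,\omega,\gamma]=0$ in $\cP_\CC$. If the class of $\omega$ lies in $W_m$, or if $K$ is mixed Tate, then $\langle\gamma,\omega\rangle=0$.
\end{proposition}

\begin{proof}
On a smooth complex of level $m$, an element of total degree at most $1$ only involves chains of degree at most $m+1$. The axioms thus show that $\langle\gamma,\omega\rangle$ vanishes if $\gamma$ is a boundary or if $\omega$ is a coboundary of global forms. They also show that the pairing is compatible with morphisms between such complexes.

Take $\varepsilon$ and $g'$ as in Theorem~\ref{thm:truncation}, and a cycle $\gamma'$ on $K'$ such that $\varepsilon_*\gamma'$ is homologous to $\gamma$. Since $K'$ and $M'$ are smooth and affine, Grothendieck's comparison theorem says that their global forms compute their cohomology after extending scalars from $k$ to $\CC$. Membership in the image of a $k$-linear map can be tested over $\CC$. Hence, $\varepsilon^*\omega$ differs by a coboundary from $g'^*\eta$ for some cocycle $\eta$ on $M'$. As $g'_*\gamma'$ is a boundary, we get
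\[
\langle\gamma,\omega\rangle=\langle\gamma',\varepsilon^*\omega\rangle=\langle\gamma',g'^*\eta\rangle=\langle g'_*\gamma',\eta\rangle=0.\qedhere
\]
\end{proof}

\subsection{Semi-algebraic integrals}

In this subsection, $k$ is the field of real algebraic numbers. In Appendix~\ref{app:symbol}, we attach to an integral $[G,f]$ in $p$ variables a family of \emph{models}. Each of them provides a smooth variety $U$ of dimension $p$, a strict normal crossing divisor $D\subset U$, a $p$-form $\omega$ on $U$, and an oriented relatively compact open subset $\Gamma\subset U(\RR)$ with boundary in $D(\RR)$. Up to sets of dimension less than $p$, there is a semi-algebraic diffeomorphism identifying $(\Gamma,\omega)$ with $(G,f\,\d x)$. By Proposition~\ref{prop:symbol}, the formula
\[
c[G,f]=[U,D,\omega,[\Gamma]]
\]
defines a homomorphism $c\colon\KZ\to\cP_\CC$.

We say that an integral has \emph{weight at most $w$} if $\omega\in W_w\H^p(U,D;\CC)$ for some model. We say that it is \emph{mixed Tate} if $S(U,D)$ is so for some model. By Lemma~\ref{lem:weights}(1), an integral in $p$ variables has weight at most $2p$.

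Let $X$ be a smooth variety. A \emph{Nash simplex} in $X(\CC)$ or in $X(\RR)$ is a semi-algebraic map from the standard simplex $\Delta^q\subset\RR^q$ which extends analytically to a neighborhood of $\Delta^q$. Let $C_q(X)$ be the $\QQ$-vector space with basis the Nash $q$-simplices in $X(\CC)$. For such a simplex $\sigma$ and a $q$-form $\omega$, we set
\[
\langle\sigma,\omega\rangle=[\Delta^q,f],\qquad\text{where }\operatorname{Re}(\sigma^*\omega)=f\,\d t_1\wedge\cdots\wedge\d t_q.
\]

\begin{lemma}\label{lem:nash}
For every $m$, this is an integration theory of level $m$ with values in $\KZ_{m+1}$. Nash simplices also compute the homology of $X(\RR)$.
\end{lemma}

\begin{proof}
Both $X(\CC)$ and $X(\RR)$ are covered by analytic semi-algebraic charts, and the usual proof for smooth simplices applies. Namely, Nash simplices compute the homology of a convex open subset of a chart, because the linear contraction onto a rational point preserves them. Barycentric subdivision also preserves them, which gives Mayer--Vietoris sequences. One then passes to finite unions and, by compactness of simplices, to arbitrary unions.

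The first identity in the definition is clear. For the second, write $\operatorname{Re}(\sigma^*\eta)$ as a sum of terms $F_i\,\d t_1\cdots\widehat{\d t_i}\cdots\d t_q$. Apply (R3) to $F_i$ in the variable $t_i$, between $0$ and $1-\sum_{j\neq i}t_j$. Up to affine changes of variables of determinant $\pm1$, the boundary terms are the integrals over the two faces of $\Delta^q$ on which this term can be non-zero. This is Stokes' formula in $\KZ_q$.
\end{proof}

\begin{lemma}\label{lem:represent}
Given a model of $[G,f]$, there is a cycle $\gamma$ on $S(U,D)$ with class $[\Gamma]$ such that $\langle\gamma_p,\omega\rangle=[G,f]$ in $\KZ_p$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nash}, the Nash chains on the real points of $S(U,D)$ compute the homology of $(U(\RR),D(\RR))$. We may thus represent $[\Gamma]$ by a cycle $\gamma$ made of real simplices. Write $\gamma_p=\sum a_j\sigma_j$.

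Choose a closed semi-algebraic set $\Sigma\subset U(\RR)$ of dimension less than $p$ which contains $D(\RR)$, the sets $\sigma_j(\partial\Delta^p)$, and the critical values of the $\sigma_j$. After enlarging it, we may assume that each component $V$ of $U(\RR)\setminus\Sigma$ is semi-algebraically diffeomorphic to an open cube. Each $V$ is either contained in $\Gamma$ or disjoint from it. We orient $V$, compatibly with $\Gamma$ in the first case.

The form $\sigma_j^*\omega$ vanishes almost everywhere on $\sigma_j^{-1}(\Sigma)$. Over each $V$, the map $\sigma_j$ is a proper local diffeomorphism, hence a trivial finite covering. By (R1) and (R2), the element $\langle\gamma_p,\omega\rangle$ is therefore the sum of the integrals of $\omega$ over the $V$, each multiplied by the local degree of $\gamma_p$ along $V$. This degree only depends on the class of $\gamma_p$ in $\H_p(U(\RR),D(\RR))$. It is $1$ if $V\subset\Gamma$ and $0$ otherwise. By (R1) and (R2) again, the sum is $[G,f]$.
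\end{proof}

\begin{theorem}\label{thm:KZ}
Let $x$ be a sum of integrals in at most $m$ variables. Assume that they all have weight at most $m$, or that they are all mixed Tate. If $c(x)=0$, and in particular if $x$ vanishes in $\KZ$, then $x$ vanishes in $\KZ_{m+1}$.
\end{theorem}

\begin{proof}
Choose models which satisfy the hypothesis, and let $K$ be the direct sum of their strata complexes. It is smooth of level $m$. The forms of the models, completed by zero on the other strata, make up a cocycle $\omega$ on $K$. The cycles of Lemma~\ref{lem:represent} make up a cycle $\gamma$. We have $[K,\omega,\gamma]=c(x)=0$ and $\langle\gamma,\omega\rangle=x$ in $\KZ_{m+1}$, so the result follows from Proposition~\ref{prop:integration}.
\end{proof}

Taking $m=2n$ gives Theorem~\ref{thm:main}(1). Taking $m=\max(n,w)$ or $m=n$ gives the refinements stated in the introduction.

\begin{remark}
The proof of Proposition~\ref{prop:symbol} shows that, without changing $\KZ_m$, one may replace (R3) with the relation $[G\times(0,1),f]=[G,f]$. Theorem~\ref{thm:main}(1) is thus also a stability statement. If $[G,f]$ and $[G',f']$ are integrals in $n$ variables which agree in $\KZ$, then $[G\times(0,1)^{n+1},f]$ and $[G'\times(0,1)^{n+1},f']$ are related by (R1) and (R2) alone, inside $\RR^{2n+1}$.
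\end{remark}

\subsection{Integrals on cubes}

We return to an arbitrary subfield $k\subset\CC$. We use two results of Ayoub; see \cite[Section~2.2]{AyoubHopf}, in particular Th\'eor\`eme~2.61 and Corollaire~2.63.
\begin{itemize}
\item The ring $\cO_p$ is the filtered colimit of the rings $\cO(U)$, where $U$ is an affine \'etale $\AA^p$-scheme with a holomorphic section $\iota$ near the closed polydisk.
\item For a smooth variety $X$, let $C_\bullet(X)$ be the complex of the cubical vector space $\QQ[X(\cO_\bullet)]$ modulo degenerate cubes. Restriction to real cubes is a quasi-isomorphism from $C_\bullet(X)$ to the cubical singular complex of $X(\CC)$.
\end{itemize}
A \emph{model} of $F\in\cO_p$ is a pair $(U,\iota)$ as above together with a lift of $F$ to $\cO(U)$. Let $D\subset U$ be the preimage of the union of the hyperplanes $z_i=0$ and $z_i=1$. We set
\[
c(F)=[U,D,F\,\d z_1\wedge\cdots\wedge\d z_p,\iota_*[0,1]^p]\in\cP_\CC,
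\]
and define the weight and the mixed Tate property of $F$ as before.

\begin{lemma}\label{lem:cubesymbol}
This defines a homomorphism $c\colon\bigcup_p\cO_p\to\cP_\CC$ which vanishes on Stokes elements.
\end{lemma}

\begin{proof}
Since the colimit is filtered, \eqref{eq:functoriality} shows that $c(F)$ is independent of the model and additive in $F$. It is compatible with $\cO_p\subset\cO_{p+1}$ by Lemma~\ref{lem:stokes}(2). It is invariant under permutations of the variables, which multiply the form and the cycle by the same sign.

It therefore suffices to treat $\St_1(F)$. Let $D'\subset D$ be the union of the faces in the directions $z_2,\ldots,z_p$. Modulo $D'$, the boundary of the cube is its face $z_1=1$ minus its face $z_1=0$. Lemma~\ref{lem:stokes}(1), applied to $F\,\d z_2\wedge\cdots\wedge\d z_p$, gives $c(\partial F/\partial z_1)=c(F|_{z_1=1})-c(F|_{z_1=0})$.
\end{proof}

\begin{theorem}\label{thm:cubes}
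Let $F$ be a sum of functions $F_j\in\cO_{p_j}$ with $p_j\leq m$. Assume that they all have weight at most $m$, or that they are all mixed Tate. If $c(F)=0$, and in particular if $F$ is a sum of Stokes elements, then $F$ is a sum of Stokes elements in $m+1$ variables.
\end{theorem}

\begin{proof}
Let $\Pi$ be the quotient of $\cO_{m+1}$ by the span of the Stokes elements in $m+1$ variables. For $\sigma\in X(\cO_q)$ and $\omega\in\Omega^q(X)$, let $\langle\sigma,\omega\rangle\in\Pi$ be the class of the coefficient of $\d z_1\wedge\cdots\wedge\d z_q$ in $\sigma^*\omega$. This pairing vanishes on degenerate cubes and is functorial.

Write $\sigma^*\eta=\sum_i(-1)^{i-1}H_i\,\d z_1\cdots\widehat{\d z_i}\cdots\d z_q$. In $\Pi$, we have
\[
\langle\sigma,\d\eta\rangle=\sum_i\frac{\partial H_i}{\partial z_i}=\sum_i\left(H_i|_{z_i=1}-H_i|_{z_i=0}\right).
\]
This is $\langle\partial\sigma,\eta\rangle$, except that the variables on each face have to be renumbered as $z_1,\ldots,z_{q-1}$. They can be renumbered one at a time thanks to the identity
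\[
H(z_j)-H(z_{j+1})=\St_j\bigl(z_jH(z_jz_{j+1})\bigr)-\St_{j+1}\bigl(z_{j+1}H(z_jz_{j+1})\bigr),
\]
in which the other variables are parameters. We thus have an integration theory of level $m$.

For a model of $F_j$, the restrictions of $\iota$ to all the faces of the polydisk form, with the usual signs, a cycle on $S(U,D)$. Its class is $\iota_*[0,1]^{p_j}$, and its pairing with the cocycle $F_j\,\d z_1\wedge\cdots\wedge\d z_{p_j}$ is $F_j$. We conclude by applying Proposition~\ref{prop:integration} to the direct sum over $j$.
\end{proof}

Taking $m=2n$ gives Theorem~\ref{thm:main}(2).

\begin{remark}\label{rem:sharp}
For $n\geq1$, at least $n+1$ variables are needed, even in the mixed Tate case. This extends Ayoub's observation for $n=1$. Set
\[
H=\prod_{i=2}^n\frac1{2-z_i},\qquad F=\left(\frac1{3-z_1}-\frac1{2+z_1}\right)H,\qquad v=1+\frac{z_{n+1}z_1(1-z_1)}6.
\]
Then $F=\St_{n+1}(H\,\partial_1v/v)-\St_1(H\,\partial_{n+1}v/v)$. Every element $\St_i(G)$ is the derivative with respect to $z_i$ of an algebraic function. If $F$ were a sum of Stokes elements in $n$ variables, taking traces would express it as a sum of partial derivatives of rational functions. This is impossible, because its iterated residue at $(3,2,\ldots,2)$ is non-zero.
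\end{remark}

\section{Nori motives of bounded weight}\label{sec:nori}

This section proves Theorem~\ref{thm:introNori}. We write $\EHM'_\infty=\EHM$.

\subsection{Diagram categories}

We use the following facts; see \cite[Chapters~7 and~9]{HMS}. The category $\EHM'_m$ consists of the finite-dimensional comodules over a coalgebra $A_m$. This coalgebra is the quotient of $\bigoplus_{i\leq m}\H^i(X,Y)\otimes\H_i(X,Y)$ by the relations $e^*\alpha\otimes\gamma=\alpha\otimes e_*\gamma$, where $e$ is a morphism of pairs or a boundary map. Every object is a subquotient of a finite sum of objects $\H_i(X,Y)$ with $i\leq m$. By Proposition~\ref{prop:affine}, we may take $X$ affine.

The matrix coefficient in $A_m$ of a linear form $\alpha$ and a vector $\gamma$ is zero if and only if $\alpha$ vanishes on the subobject generated by $\gamma$. By \eqref{eq:functoriality}, there is a linear map
\begin{equation}\label{eq:coefficients}
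A_\infty\longrightarrow\cP_\QQ,\qquad\alpha\otimes\gamma\longmapsto[X,Y,\alpha,\gamma].
\end{equation}
Finally, every object of $\EHM$ has a mixed Hodge structure, and its weight filtration is a filtration by subobjects of $\EHM$. See \cite[Section~6.3]{Arapura}, or \cite[Section~10.2]{HMS}, whose argument applies to effective motives.

\subsection{The motive of an affine complex}

The next lemma is Nori's cellular construction, in which we keep track of degrees.

\begin{lemma}\label{lem:cellular}
Let $0\leq m\leq\infty$, and let $K$ be an affine complex of level $m$. Then $\H_0(K)$ underlies an object $h(K)$ of $\EHM'_m$. This object is functorial in $K$ and compatible with the functor to $\EHM$ and with Hodge structures. For an affine pair and $i\leq m$, we have $h(K(X,Y,i))=\H_i(X,Y)$.
\end{lemma}

\begin{proof}
A \emph{cellular flag} on an affine variety $X$ is an exhaustive chain of closed subvarieties $\emptyset=X_{-1}\subset X_0\subset\cdots$ such that $\dim X_j\leq j$ and $\H_q(X_j,X_{j-1})=0$ for $q\neq j$. By the basic lemma of Beilinson and Nori, every chain of closed subvarieties with $\dim X_j\leq j$ is contained in a cellular flag \cite[Section~9.2]{HMS}. Going from sources to targets, we can choose cellular flags which are preserved by all the morphisms occurring in a given complex, or in a given morphism of complexes. Any two choices are contained in a third.

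Consider the complex $N_\bullet(X)$ in $\EHM'_m$ defined by
\[
N_j(X)=\H_j(X_j,X_{j-1})\quad(j<m),\qquad N_m(X)=\H_m(X,X_{m-1}),
\]
and $N_j(X)=0$ for $j>m$. It is obtained from the cellular chain complex by dividing out the terms of degree greater than $m$ and the boundaries in degree $m$. The subcomplex thus removed has homology only in degrees greater than $m$. Since $K$ has level $m$, the total complex of $N_\bullet(K)$ therefore has homology $\H_0(K)$ in degree $0$. This defines $h(K)$.

Enlarging the flags induces a morphism in $\EHM'_m$ which is the identity on $\H_0(K)$. Hence, $h(K)$ is independent of the flags and functorial. The projection from the full cellular complex gives the compatibility with $\EHM$. The identification of cellular with singular homology is made of long exact sequences, so it respects Hodge structures.

For a pair, the natural map $\H_i(X_i,Y_{i-1})\to\H_i(X,Y)$ is surjective. It is a morphism in $\EHM'_m$ for the usual structure on the target. It is also one for the structure $h(K(X,Y,i))$, since it is induced by the map to $N_i(X)\oplus N_{i-1}(Y)$ whose components are an inclusion of pairs and, up to sign, a boundary map. The two structures therefore agree.
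\end{proof}

\subsection{The equivalence}

\begin{proposition}\label{prop:subobjects}
Let $E$ be an object of $\EHM'_m$, and let $N$ be a subobject of its image in $\EHM$. If $E/N$ has weights at least $-m$, then $N$ is a subobject of $E$ in $\EHM'_m$.
\end{proposition}

\begin{proof}
The object $E$ is a quotient of a subobject of $h(K)$, where $K$ is a finite sum of affine complexes $K(X,Y,i)$ with $i\leq m$. Replacing $E$ and $N$ with their preimages, we may assume that $E\subset h(K)$.

Let $\gamma\in N$, and let $\alpha$ be a linear form on $E$ which vanishes on $N$. It has weight at most $m$. By strictness, it extends to an element of $W_m\H^0(K,\QQ)$, still denoted by $\alpha$. Since $N$ is a subobject in $\EHM$, the matrix coefficient of $\alpha$ and $\gamma$ vanishes in $A_\infty$. By \eqref{eq:coefficients}, we get $[K,\alpha,\gamma]=0$.

Theorem~\ref{thm:truncation} and Lemma~\ref{lem:cellular} now give a morphism $h(g')\circ h(\varepsilon)^{-1}\colon h(K)\to h(M')$ in $\EHM'_m$ whose kernel contains $\gamma$ and is annihilated by $\alpha$. Thus, $\alpha$ vanishes on the subobject of $E$ generated by $\gamma$ in $\EHM'_m$. As $\alpha$ is arbitrary, this subobject lies in $N$. As $\gamma$ is arbitrary, the result follows.
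\end{proof}

\begin{theorem}\label{thm:nori}
The functor $\EHM'_m\to\EHM$ induces an equivalence between the full subcategories of objects of weights at least $-m$.
\end{theorem}

\begin{proof}
The functor is faithful by construction. Let $E$ and $E'$ be objects of $\EHM'_m$ of weights at least $-m$. By Proposition~\ref{prop:subobjects}, the graph of a morphism $E\to E'$ in $\EHM$ is a subobject of $E\oplus E'$ in $\EHM'_m$. This proves fullness.

Now let $E$ be an object of $\EHM$ of weights at least $-m$. It is a subquotient of $h(K)$ for an affine complex $K$, which we may take smooth by Proposition~\ref{prop:resolution}. It is then a subquotient of $h(K)/W_{-m-1}$. By the dual of Lemma~\ref{lem:weights}(2), the kernel of $h(K)\to h(K_{\geq-m})$ lies in $W_{-m-1}$. By strictness, the induced morphism
\[
h(K)/W_{-m-1}\longrightarrow h(K_{\geq-m})/W_{-m-1}
\]
is injective. The object $h(K_{\geq-m})$ comes from $\EHM'_m$. By Proposition~\ref{prop:subobjects}, so does its quotient by $W_{-m-1}$, and so do all the subquotients of that quotient. One of them is $E$.
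\end{proof}

\appendix

\section{Smooth and affine replacements}\label{app:models}

This appendix adapts two standard constructions to our setting.

\subsection{Morphisms of complexes}

\begin{proposition}\label{prop:resolution}
Let $g\colon K\to M$ be a morphism of complexes. There is a morphism $\widetilde K\to\widetilde M$ of smooth affine complexes and equivalences $\widetilde K\to K$ and $\widetilde M\to M$ forming a commutative square with $g$. If $K$ or $M$ has level $m$, then so does its replacement.
\end{proposition}

\begin{proof}
Let $I$ be the category whose objects are the summands of the terms of $K$ and $M$. Its morphisms are the identities and the morphisms of varieties which are composites of those occurring in the differentials and in $g$. It is finite, and no non-empty string of non-identity morphisms returns to its source. The relations $d^2=0$ and $dg=gd$ already hold in the $\QQ$-linear additive category generated by $I$.

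A diagram of varieties indexed by such a category has a cubical hyperresolution, which satisfies cohomological descent \cite[Expos\'e~I, Th\'eor\`emes~2.15 and~6.9]{GNPP}. Thus, each $X\in I$ has a functorial augmented cubical diagram of smooth varieties $X_S$, indexed by the non-empty subsets $S$ of a finite set, with the following property. If $\widetilde X$ is the complex with $\bigoplus_{|S|=q+1}X_S$ in degree $q\geq0$, then $\widetilde X\to X$ is an equivalence.

Any diagram $(X_j)$ of smooth varieties indexed by a finite category can moreover be made affine. By the lemma of Jouanolou and Thomason \cite[Proposition~4.4]{Weibel}, there is a torsor $T_j\to X_j$ under a vector bundle such that $T_j$ is affine. Replace $X_i$ with the fiber product over $X_i$ of the pullbacks of the $T_j$ along all arrows $i\to j$. This is functorial in $i$. The result is a torsor under a vector bundle on $X_i$, so it has the same homology. It is affine over $T_i$, hence affine.

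We apply this to the diagram of all the $X_S$. The functor $X\mapsto\widetilde X$ then extends linearly, and we take for $\widetilde K$ and $\widetilde M$ the total complexes obtained from $K$ and $M$.
\end{proof}

\subsection{Pairs}

For quasi-projective varieties, the next statement follows from Jouanolou's lemma.

\begin{proposition}\label{prop:affine}
For every variety $X$, there is an affine variety $X'$ and a morphism $\pi\colon X'\to X$ such that $\pi^{-1}(S)\to S$ induces an isomorphism on homology for every locally closed subvariety $S\subset X$. In particular, $(X',\pi^{-1}(Y))\to(X,Y)$ does so for every closed subvariety $Y$.
\end{proposition}

\begin{proof}
We use induction on the size of an affine open cover. Write $X=V_1\cup V_2$, where $V_1$ is affine and $V_2$ admits a morphism $V'_2\to V_2$ as in the statement. Since $X$ is separated, $V_{12}=V_1\times_XV'_2$ is affine. A closed immersion $V_{12}\subset\AA^N$ gives closed immersions of $V_{12}$ into $V_1\times\AA^N$ and $V'_2\times\AA^N$. Gluing these two affine varieties along $V_{12}$ yields an affine variety $X'$ over $X$. The five lemma then applies to the Mayer--Vietoris sequences of the resulting closed cover of $\pi^{-1}(S)$ and of the open cover of $S$ by the $S\cap V_i$.
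\end{proof}

\section{The symbol of a semi-algebraic integral}\label{app:symbol}

Here $k$ is the field of real algebraic numbers. The use of resolution of singularities to write a convergent integral as a period of a pair is due to Belkale--Brosnan \cite{BB} and Friedrich; see \cite[Chapter~12]{HMS}. We need to know that the resulting symbol respects the three rules. We freely use semi-algebraic cell decompositions and triangulations \cite{BCR}.

\subsection{Models}

\begin{definition}
A \emph{model} of an integral $[G,f]$ in $p$ variables is a quadruple $(X,D,\omega,\Gamma)$, where
\begin{itemize}
\item $X$ is smooth and projective of pure dimension $p$, and $D\subset X$ is a strict normal crossing divisor;
\item $\omega$ is a regular $p$-form on $X\setminus D$;
\item $\Gamma$ is an oriented union of connected components of $(X\setminus D)(\RR)$.
\end{itemize}
We require that, after removing semi-algebraic subsets of dimension less than $p$, there be an orientation-preserving semi-algebraic diffeomorphism $G\to\Gamma$ which pulls $\omega$ back to $f\,\d x_1\wedge\cdots\wedge\d x_p$.
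\end{definition}

Models exist. Up to a set of dimension less than $p$, the set $G$ is a finite disjoint union of open cells on which $f$ is analytic. For each cell, resolve the singularities of the Zariski closure of the graph of $f$ in $\PP^p\times\PP^1$. We may arrange that a strict normal crossing divisor contains the exceptional locus, the points at infinity, the ramification locus over $\PP^p$, and the preimage of the Zariski closure of the boundary of the cell. Outside this divisor, the graph is open and closed in the set of real points. We take the disjoint union over the cells.

\begin{lemma}
Let $U\subset X$ be the complement of the polar divisor of $\omega$. Then the closure $\overline\Gamma$ of $\Gamma$ in $X(\RR)$ lies in $U(\RR)$.
\end{lemma}

\begin{proof}
Near a point of $\overline\Gamma$, choose real analytic coordinates in which $D$ is a union of coordinate hyperplanes. Then $\Gamma$ contains the germ of an orthant. Suppose that $\omega$ has a pole of order $e\geq1$ along $x_1=0$. Near a general point of the corresponding facet of the orthant, $\omega$ is a unit times $x_1^{-e}\,\d x_1\wedge\cdots\wedge\d x_p$. This contradicts absolute convergence.
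\end{proof}

We still write $D$ for $D\cap U$. The compact set $\overline\Gamma$ has a fundamental class $[\Gamma]$ in $\H_p(U(\RR),D(\RR))$, and hence in $\H_p(U,D)$. The \emph{symbol of the model} is $[U,D,\omega,[\Gamma]]$. By \eqref{eq:functoriality}, it is unchanged if $U$ is replaced with a smaller open subset containing $\overline\Gamma$.

\begin{lemma}\label{lem:independence}
All the models of an integral have the same symbol.
\end{lemma}

\begin{proof}
Consider two models. Their domains are identified by a semi-algebraic diffeomorphism outside sets of dimension less than $p$. Apply the construction above to the graph of this diffeomorphism in the product of the two varieties. On each component of the result, the pullbacks of the two forms agree on a Zariski dense set, and hence coincide.

We are thus reduced to comparing $(X,D,\omega,\Gamma)$ with a model $(X_1,D_1,\omega_1,\Gamma_1)$ equipped with a morphism $\rho\colon X_1\to X$ of the following kind. We have $\omega_1=\rho^*\omega$, and $\rho$ restricts to an orientation-preserving diffeomorphism from $\Gamma_1$ onto a dense open subset of $\Gamma$.

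Let $Z\subset X$ be a closed subvariety of dimension less than $p$ containing $D$, $\rho(D_1)$, and $\Gamma\setminus\rho(\Gamma_1)$. The open set $V=\rho^{-1}(U)$ is contained in $U_1$ and contains $\overline{\Gamma_1}$. The forms give compatible classes along the morphisms of pairs
\[
(U_1,D_1)\longleftarrow(V,D_1\cap V)\longrightarrow(U,Z\cap U)\longleftarrow(U,D).
\]
Since $U(\RR)$ has dimension at most $p$, a class in $\H_p(U(\RR),(Z\cap U)(\RR))$ is determined by its local degrees outside $Z$. The images of $[\Gamma_1]$ and $[\Gamma]$ in this group therefore agree, and \eqref{eq:functoriality} gives the result.
\end{proof}

\subsection{Compatibility with the rules}

\begin{proposition}\label{prop:symbol}
Sending an integral to the symbol of any of its models defines a homomorphism $c\colon\KZ\to\cP_\CC$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:independence}, we may check each rule on models of our choice. A set of measure zero has the empty model, and additivity in the domain follows by taking disjoint unions. For additivity in the integrand, apply the construction of models to the graph of $(f,f')$. This gives models of $f$, $f'$, and $f+f'$ with the same $X$, $D$, and $\Gamma$, and we compute their symbols on a common open subset containing $\overline\Gamma$.

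For (R2), we may assume by additivity that the Jacobian has constant sign. If it is positive, the two integrals have the same models. If it is negative, we pass from a model of one to a model of the other by changing the sign of $\omega$ and the orientation of $\Gamma$. This does not change the symbol.

Next, consider the special case
\begin{equation}\label{eq:cylinder}
[B\times(0,1),f(x)]=[B,f]
\end{equation}
of (R3), which corresponds to the flattening relation of Cresson--Viu-Sos \cite{CV}. If $(X,D,\omega,\Gamma)$ is a model of the right-hand side, then
\[
\left(X\times\PP^1,\ D\times\PP^1\cup X\times\{0,1,\infty\},\ \omega\wedge\d t,\ \Gamma\times(0,1)\right)
\]
is a model of the left-hand side. Their symbols agree by Lemma~\ref{lem:stokes}(2).

It remains to derive (R3) from (R1), (R2), and \eqref{eq:cylinder}. Use a cylindrical decomposition and discard sets of measure zero. We may then assume that $B$ is an open cell and that there are analytic semi-algebraic functions $a=a_0<\cdots<a_r=b$ on $B$ with the following properties. On each $G_j=\{a_{j-1}<t<a_j\}$, the function $F$ is analytic and $\partial_tF$ is either identically zero or nowhere zero. Moreover, the functions $f_j(x)=F(x,a_j(x))-F(x,a_{j-1}(x))$ are analytic.

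If $\partial_tF=0$ on $G_j$, then $f_j=0$. Otherwise, the map
\[
(x,t)\longmapsto\left(x,\frac{F(x,t)-F(x,a_{j-1}(x))}{f_j(x)}\right)
\]
is a diffeomorphism $G_j\to B\times(0,1)$ with Jacobian $\partial_tF/f_j>0$. In both cases, we obtain $[G_j,\partial_tF]=[B\times(0,1),f_j]=[B,f_j]$. Summing over $j$ gives (R3).
\end{proof}

\end{document}
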